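# Space in polynomial calculus: quadratic total space and a quadratic gap from degree

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove three results on space in polynomial calculus with resolution (PCR), over every field. Random 3-CNFs with $n$ variables require total space $\Omega(n^2)$, which is optimal. There are 3-CNFs refutable in monomial space $O(u)$ that require degree $\Omega(u^2)$, so the square-root bound of Galesi, Kołodziejczyk and Thapen is optimal. Tseitin formulas require monomial space at least linear in the treewidth of the graph.

## 1. Introduction

A PCR refutation of a CNF $F$ is a sequence of *configurations* $M_0=\emptyset,M_1,\dots$, the last of which contains $1$. Each configuration is a set of polynomials over a field in formal variables $x,\bar x$. A step does one of the following:

- downloads the monomial encoding a clause, or an axiom $x^2-x$ or $x+\bar x-1$;
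- adds a linear combination of two stored polynomials, or the product of a stored polynomial and a formal variable;
- erases polynomials.

*Monomial space* is the largest number of distinct monomials in a configuration. *Total space* is the largest number of variable occurrences in a configuration. Both measures are due to Alekhnovich, Ben-Sasson, Razborov and Wigderson [1]. Every unsatisfiable CNF in $n$ variables has a refutation of monomial space $O(n)$ and total space $O(n^2)$.

### Total space

Quadratic total space bounds for random $k$-CNFs are known in *resolution*. Bonacina, Galesi and Thapen [8] proved them for $k\ge4$. For $k=3$, Bonacina, Galesi, Huynh and Wollan [7] proved resolution total space $\Omega(n^2/\log^2n)$ and PCR monomial space $\Omega(n/\log n)$. Bennett et al. [5] removed the logarithms.

In PCR, a bound quadratic in the number of variables was known for the formula consisting of all $2^n$ clauses of width $n$ [1]. To my knowledge, no superlinear bound was known for any family of bounded width.

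Write $V(A)$ for the set of variables occurring in $A$. A CNF is an *$(r,\theta)$-expander* if $|V(A)|\ge\theta|A|$ for every set $A$ of at most $r$ clauses.

**Theorem 1.** Fix $k\ge3$ and $\theta>k/2$. Every PCR refutation of an $(r,\theta)$-expander of width at most $k$ has a configuration containing $\Omega(r)$ distinct monomials, each with $\Omega(r)$ distinct variables. In particular, its total space is $\Omega(r^2)$.

For constants $\Delta$ and $\theta<k-1$, a random $k$-CNF with $\Delta n$ clauses is an $(\Omega(n),\theta)$-expander with high probability [9, 5]. Hence **random 3-CNFs of any constant density in the unsatisfiable range have PCR total space $\Theta(n^2)$** with high probability. The same holds for every $k\ge 3$.

### Space versus degree

For bounded-width formulas, Atserias and Dalmau [3] showed that resolution clause space is at least resolution width, up to an additive constant. The analogous question for monomial space and degree is discussed in [10, 11]. The best known result is due to Galesi, Kołodziejczyk and Thapen [12]: a $k$-CNF with monomial space $s$ has resolution width at most $s^2-s+k$, and hence degree $O(s^2+k)$. We show that the square is necessary.

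**Theorem 2.** For all large $u$ there is a 3-CNF of size $2^{O(u)}$ that, over every field, has a PCR refutation of monomial space $O(u)$ but requires PCR degree $\Omega(u^2)$. Consequently it requires resolution width and clause space $\Omega(u^2)$.

Thus the Atserias–Dalmau inequality fails for PCR, and PCR can be asymptotically more space-efficient than resolution. The upper bound holds even when monomials are counted with repetitions. In terms of the formula size $N$, the separation is $O(\log N)$ versus $\Omega(\log^2N)$. I do not obtain it with formulas of size polynomial in $u$.

### Tseitin formulas

Filmus et al. [10] proved monomial space $\Omega(\sqrt n)$ for Tseitin formulas on random regular graphs of degree at least 4, and conjectured $\Omega(n)$. They proved a linear bound for expanders with doubled edges. The theorem of [12] gives $\Omega(\sqrt n)$ for all bounded-degree expanders. Austrin and Risse [4] obtained $\Omega(n/\log n)$ for expanders of sufficiently large constant degree.

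**Theorem 3.** An unsatisfiable Tseitin formula on a connected graph $G$ requires monomial space at least $(\operatorname{tw}(G)-2)/16$.

Bounded-degree expanders have linear treewidth, so this proves the conjecture, including for degree 3.

Section 3 gives a matroid method for monomial space and proves Theorem 3. Section 4 combines that method with an interpolation argument to prove Theorem 1. Section 5 proves Theorem 2 and depends only on Section 2.

## 2. Preliminaries

In the lower bounds we regard polynomials as functions on the Boolean cube, with $\bar x=1-x$. The degree of a function is that of its multilinear representation.

A *term* is a product of literals on distinct variables. As a function, every PCR monomial is zero or a term. We identify a partial assignment with its indicator term. We identify a clause with the indicator term of its falsifying assignment. A CNF is thus an indexed family of terms.

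A partial assignment $\gamma$ *kills* a term $m$ if $m|_\gamma=0$, and *decides* it if $m|_\gamma$ is constant. A solution of a CNF kills all its clauses. The CNF $G|_\gamma$ consists of the restrictions of the clauses not killed by $\gamma$.

For $G$ of width at most $D$, write $G\vdash_D f$ if $f$ lies in the smallest linear space that contains $G$ and is closed under $g\mapsto xg$ for $\deg g<D$. A PCR refutation of degree $D$ gives $G\vdash_D1$. We use two facts.

**(F1)** If $G\vdash_D f$, then $G|_\gamma\vdash_D f|_\gamma$.

**(F2)** Suppose $A\subseteq G$, $V(A)\subseteq X$ and $|X|\le D$. If $f$ depends only on $X$ and vanishes on the solutions of $A$, then $G\vdash_Df$.

The first follows by induction on the derivation. For the second, expand $f$ in the indicators of the assignments to $X$ that falsify $A$.

A *basic monomial* is a term with no negated variables. Order these by degree and then lexicographically. A basic monomial is *reducible modulo $A$* if it agrees, on the solutions of $A$, with a linear combination of smaller ones. Irreducibility modulo $A$ implies irreducibility modulo each subset of $A$.

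Let $\mathrm{NF}_A(f)$ be the unique combination of irreducible monomials agreeing with $f$ on the solutions of $A$. The monomials of $\mathrm{NF}_A(\nu)$ are at most $\nu$ in the order. They use only variables of $\nu$ and $A$, as one sees by setting all other variables to zero.

The next lemma is the method of Alekhnovich and Razborov [2]; see also [14]. We include a proof because we need one closure that works for all subformulas. A variable is *unique* in $A$ if it occurs in exactly one clause of $A$.

**Lemma 4.** Let $G$ have width at most $D$. Suppose that each $A\subseteq G$ with $|A|\le r$ has at least $\delta|A|$ unique variables, where $\delta>0$ and $r\ge2D/\delta+1$. Then each basic monomial $\nu$ of degree at most $D$ has a set $\mathrm{cl}(\nu)\subseteq G$ of size at most $D/\delta$ with the following property. For every $G'\subseteq G$, the linear map defined by
$$R(\nu)=\mathrm{NF}_{\mathrm{cl}(\nu)\cap G'}(\nu)$$
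satisfies
$$R(1)=1,\qquad R(C)=0\quad(C\in G'),\qquad R(xf)=R(xR(f))\quad(\deg f<D).$$
In particular, $G\nvdash_D1$.

*Proof.* For $|Y|\le D$, call $A$ *$Y$-tight* if $|A|\le r$ and all its unique variables lie in $Y$. Such a set has size at most $|Y|/\delta$. The union of two $Y$-tight sets is therefore $Y$-tight, and there is a largest one, $\mathrm{cl}(Y)$. Put $\mathrm{cl}(\nu)=\mathrm{cl}(V(\nu))$. Since $\mathrm{cl}(\emptyset)=\emptyset$, we have $R(1)=1$. For $|Y'|\le D$,
$$Y'\subseteq Y\cup V(\mathrm{cl}(Y))\quad\Longrightarrow\quad\mathrm{cl}(Y')\subseteq\mathrm{cl}(Y),\tag{1}$$
because the union of the two closures is $Y$-tight.

Let $\mathrm{cl}(\nu)\subseteq A$ with $|A|\le r$. We first show that if $\nu$ is reducible modulo $A\cap G'$, then it is reducible modulo $\mathrm{cl}(\nu)\cap G'$. If $A\ne\mathrm{cl}(\nu)$, some $C\in A$ contains a variable outside $\nu$ that is unique in $A$. Necessarily $C\notin\mathrm{cl}(\nu)$. In the identity reducing $\nu$, fix this variable so as to kill $C$. This shows that $\nu$ is reducible modulo $(A\setminus\{C\})\cap G'$. Now iterate.

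By (1), each monomial $\nu'$ of $R(\nu)$ has $\mathrm{cl}(\nu')\subseteq\mathrm{cl}(\nu)$. It is therefore irreducible modulo $\mathrm{cl}(\nu')\cap G'$, and hence modulo $A\cap G'$. So $R(\nu)=\mathrm{NF}_{A\cap G'}(\nu)$.

Taking $A=\mathrm{cl}(V(C))\cup\{C\}$ gives $R(C)=0$. Taking $A=\mathrm{cl}(x\nu)$ and using (1) gives $R(x\nu)=R(xR(\nu))$. Finally, for $G'=G$, the kernel of $R$ contains everything derivable from $G$ but does not contain $1$. ∎

## 3. A matroid method for monomial space

An *$h$-free system* consists of a matroid on the variables, with rank function $\mathrm{rk}$, and a nonempty family $\mathcal H$ of partial assignments that is closed under subassignments and has the following extension property:

> Let $\gamma\in\mathcal H$ have domain $Y$, let $x\notin Y$, and suppose $\mathrm{rk}(Y+x)\le h$. Then some value of $x$ extends $\gamma$ within $\mathcal H$. If $\mathrm{rk}(Y+x)>\mathrm{rk}(Y)$, both values do.

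The next lemma replaces the locality lemmas of [1, 6], which use Hall's theorem. We use Rado's theorem [15]: a family of sets in a matroid has an independent system of distinct representatives if the union of every $j$ of the sets has rank at least $j$.

**Lemma 5.** Fix an $8s$-free system, and let $W_0=\emptyset,W_1,\dots,W_T$ be sets of at most $s$ terms each. There are $\gamma_1,\dots,\gamma_T\in\mathcal H$, with domains of rank at most $8s$, such that:

1. $\gamma_t$ decides all terms in $W_{t-1}\cup W_t$;
2. for $t<T$, the assignments $\gamma_t$ and $\gamma_{t+1}$ give each term in $W_t$ the same value.

*Proof.* Put $W_{T+1}=\emptyset$. Going forward in time, we construct indexed families $K_t$ of terms satisfying
$$|K_t|\le2s,\qquad \mathrm{rk}(V(B))\ge2|B|\quad\text{for all }B\subseteq K_t.\tag{2}$$
Start with $K_0=B_0=U_0=X_0=\emptyset$. At step $t$, choose $B_t\subseteq K_{t-1}$ and $U_t\subseteq W_t$ minimizing
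$$\mathrm{rk}(X_t)-|B_t|-2|U_t|,\qquad\text{where }X_t=V(B_t)\cup V(U_t).$$
Comparison with the empty choice gives
$$2|B_t|\le\mathrm{rk}(X_t)\le|B_t|+2|U_t|.$$
Hence $|B_t|\le2|U_t|$ and $\mathrm{rk}(X_t)\le4s$. Minimality also gives, for all $B\subseteq K_{t-1}\setminus B_t$ and $U\subseteq W_t\setminus U_t$,
$$\mathrm{rk}(X_t\cup V(B)\cup V(U))-\mathrm{rk}(X_t)\ge|B|+2|U|.\tag{3}$$

Set $K_t=B_t\sqcup(W_t\setminus U_t)$. Its size is at most $2s$. For $B\subseteq B_t$ and $U\subseteq W_t\setminus U_t$, submodularity and (3) give
$$\mathrm{rk}(V(B)\cup V(U))\ge\mathrm{rk}(V(B))+2|U|\ge2|B|+2|U|.$$
So (2) is preserved.

Now go backward. Suppose that $\sigma_t\in\mathcal H$ has domain $X_t$ and kills $B_t$. For $t=T+1$ the empty assignment will do. Apply Rado's theorem in the matroid contracted by $X_t$. By (3), the terms of $(K_{t-1}\setminus B_t)\sqcup(W_t\setminus U_t)$ have distinct representative variables that are independent over $X_t$. Extend $\sigma_t$ by setting each representative so as to kill its term. The domain then has rank at most $|K_{t-1}|+2|W_t|\le4s$. Extend further to $X_{t-1}$, reaching rank at most $8s$. Call the result $\gamma_t\in\mathcal H$.

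Since $\gamma_t$ kills all of $K_{t-1}$, its restriction $\sigma_{t-1}$ to $X_{t-1}$ kills $B_{t-1}$, and we can continue. Both $\gamma_t$ and $\gamma_{t+1}$ kill $W_t\setminus U_t$. Both extend $\sigma_t$, which decides $U_t$. ∎

**Corollary 6.** If no assignment of an $h$-free system falsifies a clause of $F$, then $F$ requires monomial space greater than $h/8$.

*Proof.* Otherwise apply Lemma 5 with $W_t$ the set of terms of $M_t$. If $M_{t-1}$ vanishes under $\gamma_t$, so does $M_t$: inferences are sound, and a downloaded clause is decided but not falsified. Then $M_t$ also vanishes under $\gamma_{t+1}$. By induction, the polynomial $1$ vanishes, which is absurd. ∎

**Lemma 7.** Let $G$ be an $(r,1+\eta)$-expander with $\eta>0$, and let $0\le h\le\eta r/2$ be an integer. Let $\mathcal H$ consist of the partial assignments that, for every $A\subseteq G$ with $|A|\le r/2$, extend to a solution of $A$. There is a matroid making $\mathcal H$ an $h$-free system, in which every set of rank at most $h$ has size at most $(1+1/\eta)h$.

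*Proof.* For $|A|\le r$, put $\partial(Y,A)=|Y\cup V(A)|-|A|$. This is at least $\eta|A|$. Define
$$\mathrm{rk}(Y)=\min\Bigl(h+1,\ \min_{|A|\le r}\partial(Y,A)\Bigr).$$
If $\mathrm{rk}(Y)\le h$, a minimizer $A$ has size at most $h/\eta\le r/2$. This gives the size bound on $Y$.

The function $\mathrm{rk}$ is monotone, vanishes on $\emptyset$, and grows by at most one when a variable is added. Submodularity is immediate if one of the two sets has rank $h+1$. Otherwise it follows by taking minimizers $A,A'$ in
$$\partial(Y\cup Y',A\cup A')+\partial(Y\cap Y',A\cap A')\le\partial(Y,A)+\partial(Y',A').$$
So $\mathrm{rk}$ is a matroid rank function.

For the extension property, let $A_0$ be a minimizer for $Y+x$, and put $X_0=(Y+x)\cup V(A_0)$. By minimality, $|V(A)\setminus X_0|\ge|A|$ for each $A$ disjoint from $A_0$ with $|A|\le r/2$. By Hall's theorem, every assignment to $X_0$ that satisfies $A_0$ is in $\mathcal H$. The given $\gamma$ has such an extension.

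If $\mathrm{rk}(Y+x)>\mathrm{rk}(Y)$, take $A_0$ to be a minimizer for $Y$. Then $x\notin V(A_0)$, and $A_0$ is also a minimizer for $Y+x$. So either value of $x$ can be used. ∎

### Proof of Theorem 3

The variables are the edges of $G$. Each vertex has a charge in $\mathbb Z_2$, and the total charge is odd. The clauses at a vertex say that its incident edges sum to its charge.

We may assume $\operatorname{tw}(G)\ge3$. Put $h=\lfloor(\operatorname{tw}(G)-1)/2\rfloor$. We use the cographic matroid, in which $Y$ is independent if $G-Y$ is connected.

By Seymour and Thomas [16], $G$ has a *bramble* whose members cannot all be met by $\operatorname{tw}(G)\ge2h+1$ vertices. A bramble is a family of connected vertex sets, any two of which intersect or are joined by an edge. Call a vertex set $C$ *big* if, for every set $Q$ of at most $h+1$ vertices, some member meets $C$ and avoids $Q$. Supersets of big sets are big, and singletons are not big.

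*Claim: if $\mathrm{rk}(Y)\le h$, exactly one component of $G-Y$ is big.*

Let $Y_0$ be a basis of $Y$, and let $Q_0$ consist of one end of each edge of $Y_0$. The edges of $Y\setminus Y_0$ join the components of $G-Y$ into a tree. Let $e$ be a tree edge with an end $z$. No edge of $G-(Q_0+z)$ joins the two sides of $e$, so all members avoiding $Q_0+z$ lie on one side. This side does not depend on $z$, since some member avoids $Q_0$ and both ends. Orient $e$ toward it. No component on the other side is big, so at most one component is big.

Let $C$ be a sink of the oriented tree. Given $|Q|\le h+1$, take a member avoiding $Q\cup Q_0$. If it missed $C$, it would have a vertex beyond some tree edge at $C$ while avoiding that edge's end in $C$. This contradicts the orientation. So $C$ is big, proving the claim.

Let $\mathcal H$ consist of the assignments whose domain $Y$ has rank at most $h$ and for which every non-big component of $G-Y$ has even residual charge. This family contains the empty assignment. It is closed under subassignments, since components merge and their charges add.

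Consider extending to an edge $x$. If $x$ increases the rank, it is not a bridge of $G-Y$, and both values are allowed. Otherwise it splits a component in two. Choose its value so that a non-big part has even charge. The other part is then big or has even charge.

Finally, a falsified clause would give an odd singleton component, which is excluded. Corollary 6 gives monomial space greater than $h/8\ge(\operatorname{tw}(G)-2)/16$. ∎

## 4. Quadratic total space

A configuration of small total space has few terms of high degree, but may have many of low degree. We will consider the first configuration that has a consequence of moderate degree not derivable in low degree. Before that time, interpolation lets us eliminate all the low-degree terms. Lemma 5 then applies to what remains.

For a set $X$ of variables, let $G_X$ consist of the clauses of $G$ contained in $X$. Let $G^X$ consist of all the other clauses, with their $X$-literals deleted. If $\alpha\in\{0,1\}^X$ satisfies $G_X$, then $G|_\alpha\subseteq G^X$. We need a standard closure lemma.

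**Lemma 8.** Let $G$ be an $(r,\theta)$-expander with $r\ge2$. Let $0<\varepsilon<\theta$ and $|Y|\le\varepsilon r/2$. There is $X\supseteq Y$ such that $|X|\le\theta|Y|/\varepsilon$, $|G_X|\le r/2$, and $G^X$ is an $(r/2,\theta-\varepsilon)$-expander.

*Proof.* Choose $A$ with $|A|\le r$ minimizing $|X|-(\theta-\varepsilon)|A|$, where $X=Y\cup V(A)$. Then
$$\theta|A|\le|X|\le|Y|+(\theta-\varepsilon)|A|.$$
So $|A|\le|Y|/\varepsilon\le r/2$ and $|X|\le\theta|Y|/\varepsilon$. By minimality, $|V(A')\setminus X|\ge(\theta-\varepsilon)|A'|$ for each $A'$ disjoint from $A$ with $|A'|\le r/2$. In particular, $A=G_X$. ∎

### Proof of Theorem 1

Let $F$ be the formula. We may assume that $r$ is large. Put
$$\varepsilon=\min\Bigl(1,\frac{\theta-k/2}{3}\Bigr),\qquad D=\Bigl\lfloor\frac{\varepsilon r}{5}\Bigr\rfloor,\qquad s=\Bigl\lfloor\frac{\varepsilon D}{50\,\theta}\Bigr\rfloor.$$
Then $s=\Omega(r)$ and $50s\le D\le r/5$. Write $\vdash$ for $\vdash_D$.

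A set $A$ of clauses of width at most $k$ has at least $2|V(A)|-k|A|$ unique variables. Lemma 4, with $\delta=2\varepsilon$, therefore gives
$$G\nvdash1\quad\text{for every }(r/4,\theta-2\varepsilon)\text{-expander }G\text{ of width at most }k.\tag{4}$$

Call a term *wide* if its degree exceeds $s$, and *huge* if its degree exceeds $48s$. Suppose, for a contradiction, that $F$ has a refutation with at most $s$ wide terms in each configuration. We may assume that the last configuration is $\{1\}$.

**Step 1: the first configuration that is not clean.** Call $M_t$ *clean* if $F\vdash\beta p$ for every $p\in M_t$ and every assignment $\beta$ to at most $s$ variables that kills all huge terms of $M_t$.

Any assignment killing those terms has a subassignment of size at most $s$ that does so. By (F1), if $M_t$ is clean and $p\in M_t$, then
$$F|_\rho\vdash p|_\rho\quad\text{whenever $\rho$ kills all huge terms of }M_t.\tag{5}$$

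The first configuration is clean, and by (4) the last is not. Let $M_T$ be the first that is not clean, with witnesses $\beta$ and $p^*$. Thus $F\nvdash\beta p^*$ and $\deg(\beta p^*)\le49s$.

Among all $f$ with $F\vdash f-\beta p^*$, choose one whose leading basic monomial $\mu$ is least. No such $f$ is zero, and $\deg\mu\le49s$. Apply Lemma 8 to $V(\mu)\cup V(\beta)$, obtaining $X$ with $|X|\le D$. Let $S\subseteq\{0,1\}^X$ be the set of solutions of $F_X$. Put $F'=F^X$. This is an $(r/2,\theta-\varepsilon)$-expander on the set $Z$ of remaining variables.

By (F2) and the choice of $f$, the monomial $\mu$ is irreducible modulo $F_X$. Hence there are scalars $\lambda_\alpha$, for $\alpha\in S$, such that
$$\sum_\alpha\lambda_\alpha\mu(\alpha)=1,\qquad\sum_\alpha\lambda_\alpha\nu(\alpha)=0\quad\text{for all basic monomials $\nu<\mu$ on }X.$$
The $X$-part of every other monomial of $f$ is smaller than $\mu$. So $\sum_\alpha\lambda_\alpha f|_\alpha$ is a nonzero constant $c$. By (F1),
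$$F'\vdash c-\sum_{\alpha\in S}\lambda_\alpha\,\beta(\alpha)\,p^*|_\alpha.\tag{6}$$

**Step 2: assignments to $Z$.** Let $W_t$ be the set of $Z$-parts of the wide terms of $M_t$. The formula $F'$ is an $(r/2,3/2)$-expander, and $8s\le r/8$. Lemmas 7 and 5 give assignments $\gamma_1,\dots,\gamma_T$ for the sets $W_t$. Each assigns at most $24s$ variables and is consistent with every set of at most $r/4$ clauses of $F'$. We claim that
$$F'|_{\gamma_t}\nvdash1.\tag{7}$$
Apply Lemma 8 to $F'$ and the domain of $\gamma_t$, obtaining $X'$. Since $|F'_{X'}|\le r/4$, we can extend $\gamma_t$ to an assignment $y$ on $X'$ that satisfies $F'_{X'}$. Then $F'|_y\subseteq(F')^{X'}$, so (7) follows from (4) and (F1).

**Step 3: interpolation.** Fix $t$. Let $U$ consist of those $X$-parts of terms of $M_t$ that have degree greater than $24s$. Then $|U|\le s$. Let $S_t$ be the set of assignments in $S$ that kill all of $U$.

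*Claim: a polynomial $g$ on $X$ of degree at most $s$ that vanishes on $S_t$ vanishes on $S$.*

Suppose that $g$ does not vanish on $S$. Replace it by $\mathrm{NF}_{F_X}(g)$, and let $\nu$ be its leading monomial. Choose $A\subseteq F_X$ and $B\subseteq U$ minimizing
$$|Y|-|A|-|B|,\qquad\text{where }Y=V(\nu)\cup V(A)\cup V(B).$$
Comparison with the empty choice gives $|Y|\le2s+|A|$. Expansion gives $|A|\le2|Y|/3$. Hence $|Y|\le6s$, which forces $B=\emptyset$.

By minimality and Hall's theorem, the terms of $(F_X\setminus A)\sqcup U$ have distinct representative variables in $X\setminus Y$. So some assignment $z$ to $X\setminus Y$ kills them all. The leading monomial of $g|_z$ is still $\nu$, and $\nu$ is irreducible modulo $A$. Therefore $g|_z$ is nonzero at some solution $y\in\{0,1\}^Y$ of $A$. Since $y\cup z\in S_t$, this proves the claim.

By linear algebra, for each $\alpha\in S$ there are scalars $c_y$ such that $g(\alpha)=\sum_{y\in S_t}c_yg(y)$ for all $g$ on $X$ of degree at most $s$. For $p\in M_t$ define
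$$\tilde p_\alpha=p|_\alpha-\sum_{y\in S_t}c_y\,p|_y.$$
Every term of $p$ that is not wide cancels in this expression. So $\tilde p_\alpha$ is a linear combination of the terms in $W_t$.

**Step 4: induction along the refutation.** Say that $\gamma$ *supports* $M_t$ if
$$F'|_\gamma\vdash p|_{\alpha\cup\gamma}\qquad\text{for all }p\in M_t,\ \alpha\in S.$$
Trivially, $\gamma_1$ supports $M_0$.

*If $\gamma_t$ supports $M_{t-1}$, then it supports $M_t$.* A downloaded axiom restricts to zero or to a clause of $F'|_{\gamma_t}$. Erasures and linear combinations are immediate. For multiplication, note that $\alpha\cup\gamma_t$ decides every wide term of $M_{t-1}$. The restricted premise thus has degree at most $s<D$ and may be multiplied by a literal.

*If $t<T$ and $\gamma_t$ supports $M_t$, then so does $\gamma_{t+1}$.* Let $\gamma$ be either of these two assignments, and let $y\in S_t$. A huge term of $M_t$ has more than $24s$ variables in $X$ or more than $24s$ variables in $Z$. In the first case $y$ kills it. In the second case $\gamma$ decides its $Z$-part while assigning at most $24s$ variables, so $\gamma$ kills it.

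Since $M_t$ is clean, (5) gives $F'|_\gamma\vdash p|_{y\cup\gamma}$ for all $y\in S_t$ and $p\in M_t$. Therefore
$$F'|_\gamma\vdash p|_{\alpha\cup\gamma}-\tilde p_\alpha|_\gamma.$$
Here $\tilde p_\alpha|_\gamma$ is a constant. By (7), $\gamma$ supports $M_t$ exactly when all these constants are zero. The constants depend only on the values of the terms in $W_t$, on which $\gamma_t$ and $\gamma_{t+1}$ agree.

By induction, $\gamma_T$ supports $M_T$. Restricting (6) by $\gamma_T$ now gives $F'|_{\gamma_T}\vdash1$, contradicting (7). So some configuration has more than $s$ terms of degree greater than $s$. ∎

## 5. Degree can be quadratic in monomial space

We first construct a flow contradiction with small cuts that is hard for a player who can remember only *true* variables. We then replace its variables by long disjunctions. PCR can represent the negation of such a disjunction by one monomial, whereas a low-degree proof turns out to be no stronger than the one-sided player.

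The construction is motivated by the quadratic gap between black and black-white pebbling [13], and by the familiar OR-substitution in pebbling formulas. No result about pebbling is used.

### 5.1 The flow formula

Put $w=u^2-1$, $q=3u+2$ and $\ell=u^22^u$. The directed graph has vertices $(t,i,j)$ with $0\le t\le\ell$ and $i,j\in[q]$. Its edges are partitioned into *lines*. For $1\le t\le\ell$, line $i$ of *level* $t$ is the directed path
$$(t-1,1,i),\ \dots,\ (t-1,q,i),\ (t,i,1),\ \dots,\ (t,i,q).$$
Each vertex has total degree at most 4, and every edge goes forward in lexicographic order. The source is $o=(0,1,1)$.

Each edge $e$ has two Boolean variables $a_e,b_e$, which we call *atoms*. For each vertex $z$ put
$$E_z=\sum_{e\text{ out of }z}(a_e-b_e)-\sum_{e\text{ into }z}(a_e-b_e)-[z=o].$$
Then $\sum_zE_z=-1$. For each $z$ and each assignment to its at most 8 atoms that makes the integer $E_z$ nonzero, the CNF $\Phi$ has the clause excluding that assignment.

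Write a clause as $B\to H$, meaning $\bigwedge B\to\bigvee H$. The set $B$ is its *body*, and the elements of $H$ are its *heads*.

**Lemma 9.** There is a nonempty family $\mathcal Q$ of sets of atoms, closed under subsets, with the following property. If $Q\in\mathcal Q$, $|Q|<w$, and $B\to H$ is a clause of $\Phi$ with $B\subseteq Q$, then $Q+v\in\mathcal Q$ for some $v\in H$.

*Proof.* Consider a game in which an opponent holds a set $Q$, initially empty. He may erase atoms. When $|Q|<w$, he may present a clause whose body is in $Q$, and we must add one of its heads to $Q$. We give a strategy that can always answer. The sets reachable under it form $\mathcal Q$.

*Routes.* Divide the levels into $2^u$ consecutive *groups* of $u^2$ levels each. A *route of length $T$* chooses one line $i_t$ at each level of the first $T$ groups, with $i_1=1$. Its path starts at $o$, switches from level $t$ to level $t+1$ at $(t,i_t,i_{t+1})$, and ends at the last vertex of its last line. Starting from any route, we maintain the invariant that $b_e\notin Q$ for all edges $e$ on the path.

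*Answers.* Assign $(a_e,b_e)=(1,0)$ on the path, $(1,1)$ on the other edges that have an atom in $Q$, and $(0,0)$ elsewhere. This makes all of $Q$ true and satisfies every vertex equation except the one at the end of the path. If the presented clause belongs to another vertex, we answer with a true head, which preserves the invariant. Otherwise we first *move* to a route of different length, as described next, and then answer in the same way.

*Moves.* A line is *marked* if one of its atoms is in $Q$. The *load* of a level is the number of its marked lines that are not in the route. The load of a group is the maximum load of its levels. Answers and erasures never increase loads, and the group loads sum to at most $w<u^2$.

If all loads are at most $3u$, we can move from length $T$ to any other length $T'$. Since $|Q|<u^2$, group $\min(T,T')$ has a level $t$ whose route line is unmarked. Keep $i_1,\dots,i_t$ and choose unmarked lines at all later levels of the new route. These exist because $q=3u+2$. Every new edge of the path lies on an unmarked line, so the invariant is preserved. The move increases loads only in the groups between $T$ and $T'$ inclusive, and by at most one.

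*Choosing the moves.* It remains to keep all loads at most $3u$. We use the following recursive procedure, which is suspended after each move and resumed when another move is needed. Its argument $I$ is an interval of $2^h$ groups containing the current length, and $0\le h\le u$.

> $\mathrm{Play}(0,I)$ returns immediately.
>
> For $h\ge1$, $\mathrm{Play}(h,I)$ repeats the following. Move to a length in the half $J$ of $I$ that does not contain the current length. Run $\mathrm{Play}(h-1,J)$. When it returns, return if the total load of $I\setminus J$ is at least $u$.

We claim that if all loads in $I$ are initially at most $2u-h$, then they stay at most $2u+h$ during the call. Moreover, if the call returns, the total load of $I$ is then at least $hu$.

This is trivial for $h=0$. For $h\ge1$, note that the recursive call on $J$ increases no load outside $J$. Consider the moment before a move made by the outer loop. The half about to be entered has loads at most $2u-h$, either by the initial assumption or because its total load was just found to be less than $u$. The other half has loads at most $2u+h-1$, by the initial assumption or by induction. After the move, all loads in $I$ are at most $2u+h$, and the hypothesis for the recursive call holds. On return, the total load is at least $(h-1)u+u$. This proves the claim.

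Run $\mathrm{Play}(u,[2^u])$. Loads never exceed $3u$. The call never returns, since returning requires total load at least $u^2$. ∎

### 5.2 The lifted formula

Put $d=\lfloor(w-1)/2\rfloor$, $L=2d+1$ and $N=(80L)^2$. For each clause $C=(B\to H)$ of $\Phi$ with $H\ne\emptyset$, introduce atoms $g_{C,1},\dots,g_{C,L}$ and replace $C$ by the chain
$$B\to g_{C,1},\qquad g_{C,j}\to g_{C,j+1}\quad(j<L),\qquad g_{C,L}\to H.$$
Keep the clauses without heads. Call the result $\Phi^+$. Each atom is a head of at most 512 of its clauses.

Give each atom $v$ of $\Phi^+$ its own $N$ variables $x_{v,1},\dots,x_{v,N}$, called its *witnesses*. An *instance* of a clause chooses one witness for each body atom. For each instance and each head $v$, we will fix a *block* of at most 80 witnesses of $v$.

The formula $\Psi$ has one clause for each instance: the chosen body witnesses imply the disjunction of all variables in the blocks of that instance. It has width at most 648 and size $2^{O(u)}$.

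A *rule* is obtained from a clause of $\Psi$ by keeping its body and exactly one of its blocks. We choose the blocks so that
$$\text{every set of $j\le L$ rules has at least $j$ unique variables.}\tag{8}$$

To do so, fix an atom $v$. For large $u$ it has at most $N^9$ blocks. Form each by 80 independent uniform draws. If $j\le L$ given blocks cover fewer than $60j$ witnesses, then at least $20j$ draws repeat earlier ones. This has probability at most
$$2^{80j}(80j/N)^{20j}\le(2^{80}N^{-10})^j.$$
The union bound is at most $\sum_{j\ge1}(2^{80}/N)^j$, which is less than 1 for large $u$.

Fix a successful choice for every atom. Different atoms have disjoint witnesses, so any $j\le L$ blocks cover at least $60j$ variables. At least $40j$ of these lie in exactly one block, and the bodies of the $j$ rules contain at most $8j$ variables. This proves (8).

### 5.3 The space upper bound

In this subsection polynomials are formal. Put
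$$m_v=\prod_{i=1}^N\bar x_{v,i},\qquad P(B,H)=\prod_{v\in B}(1-m_v)\prod_{v\in H}m_v.$$
A derived polynomial with $O(1)$ monomials can be multiplied by any polynomial with $O(1)$ monomials in constant monomial space, one variable at a time.

First, $P(B,H)$ is derivable from $\Psi$ in constant space for every clause $B\to H$ of $\Phi^+$. Indeed, for every choice of body witnesses, their product times $\prod_{v\in H}m_v$ is a multiple of an axiom. Suppose that $f$ has $O(1)$ monomials and that each $x_{v,i}f$ is derivable in constant space. The axiom $x_{v,i}+\bar x_{v,i}-1$ then gives $(1-\bar x_{v,i})f$. Using
$$1-\prod_{j\le i}\bar x_{v,j}=(1-\bar x_{v,i})+\bar x_{v,i}\Bigl(1-\prod_{j<i}\bar x_{v,j}\Bigr)$$
for $i=1,\dots,N$, we derive $(1-m_v)f$ in constant space. Nesting this procedure at most 8 times yields $P(B,H)$.

The same holds for every clause of $\Phi$. We proceed along its chain using the identity
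$$P(B,H)=P(B,\{g\})\,P(\emptyset,H)+P(B,\emptyset)\,P(\{g\},H).$$

Let $\hat E_z$ be $E_z$ with each atom $v$ replaced by $1-m_v$. By multilinear interpolation, $\hat E_z$ is a linear combination of the polynomials $P(B,H)$ for the clauses at $z$. So it too is derivable in constant space.

Finally, add the $\hat E_z$ in lexicographic order, keeping only the running sum. Only edges leaving the current initial segment contribute nonconstant monomials. There is at most one such edge on each line, and these lines belong to at most two levels. The running sum therefore has at most $4q+1$ monomials, and its final value is $-1$. This refutes $\Psi$ in monomial space $O(u)$.

### 5.4 The degree lower bound

We show that $\Psi\nvdash_d1$. We may assume $d\ge648$.

A *selector* $\chi$ chooses a head $\chi(C)$ for each clause $C$ of $\Phi$ that has heads. Let $G_\chi$ contain all the rules, except that for instances of $g_{C,L}\to H$ it contains only the rules for the head $\chi(C)$. By (8), Lemma 4 applies to the family of all rules with $D=d$, $\delta=1$ and $r=L$. Let $R_\chi$ be the operator for the subfamily $G_\chi$. Write $[\mu]f$ for the coefficient of a basic monomial $\mu$ in $f$.

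Say that $C$ is *active* in $\mu$ if $\mu$ contains a witness of some $g_{C,j}$. Define
$$\pi(\mu,\chi)=\{\text{atoms of $\Phi$ with a witness in }\mu\}\ \cup\ \{\chi(C):C\text{ active in }\mu\}.$$
This set has size at most $\deg\mu$.

**Lemma 10.** Let $\mu,\nu$ be basic monomials of degree at most $d$.

(a) If $[\mu]R_\chi(\nu)\ne0$, then each variable of $\nu$ is a witness of one of the following:

- an atom in $\pi(\mu,\chi)$;
- an atom $g_{C,j}$ with $C$ active in $\mu$;
- an atom $g_{C,j}$ with $j\le d$ and the body of $C$ contained in $\pi(\mu,\chi)$.

(b) The value $[\mu]R_\chi(\nu)$ is unchanged if $\chi$ is modified only at clauses $C$ for which $\mu$ contains no witness of any $g_{C,j}$ with $j>d$.

*Proof.* Let $A=\mathrm{cl}(\nu)\cap G_\chi$, so $|A|\le d$. Start with $Y=V(\mu)$. Whenever a rule of $A$ has its body in $Y$, *fire* it by adding its block to $Y$. Continue as long as possible, and let $A_0$ be the set of fired rules.

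At most $d$ rules fire, and chains have length $L=2d+1$. So a rule at the end of the chain of $C$ can fire only if $\mu$ contains a witness of some $g_{C,j}$ with $j>d$. It follows that every atom of $\Phi$ with a witness in $Y$ lies in $\pi(\mu,\chi)$. A chain that is not active in $\mu$ can be entered only from its body, and is then followed for at most $d$ steps. Thus all variables of $Y$ are as described in (a). Since $\mathrm{cl}(\nu)$ does not depend on $\chi$, the modifications in (b) change neither $A_0$ nor $Y$.

Let $\sigma$ set every variable outside $Y$ to zero. It leaves the rules of $A_0$ untouched and kills all other rules of $A$. Hence $\mathrm{NF}_A(\nu)|_\sigma$ agrees with $\nu|_\sigma$ on the solutions of $A_0$. Its monomials are among those of $\mathrm{NF}_A(\nu)$, so they are irreducible modulo $A_0$. It therefore equals $\mathrm{NF}_{A_0}(\nu|_\sigma)$. As $V(\mu)\subseteq Y$, we obtain
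$$[\mu]R_\chi(\nu)=[\mu]\,\mathrm{NF}_{A_0}(\nu|_\sigma).$$
The right side is zero unless $V(\nu)\subseteq Y$. It depends on $\chi$ only through $A_0$ and $Y$. ∎

Call $(\mu,\chi)$ *admissible* if $\deg\mu\le d$ and $\pi(\mu,\chi)\in\mathcal Q$. Define the linear space
$$\mathcal J=\{f:\ \deg f\le d\ \text{ and }\ [\mu]R_\chi(f)=0\text{ for all admissible }(\mu,\chi)\}.$$
Since $(1,\chi)$ is admissible and $R_\chi(1)=1$, we have $1\notin\mathcal J$. It remains to show that $\mathcal J$ contains $\Psi$ and is closed under the multiplication rule.

*Axioms.* For each $\chi$, a clause of $\Psi$ with heads is a multiple of a rule in $G_\chi$, so $R_\chi$ maps it to zero. A clause without heads is a basic monomial $\nu$ made of witnesses for the body of a clause $B\to\emptyset$ of $\Phi$. If $[\mu]R_\chi(\nu)\ne0$ for an admissible pair, Lemma 10(a) gives $B\subseteq\pi(\mu,\chi)$. This contradicts Lemma 9.

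*Multiplication.* Let $\deg f<d$, and suppose that $[\mu]R_\chi(xf)\ne0$ for an admissible pair. We show that $f\notin\mathcal J$. Since $R_\chi(xf)=R_\chi(xR_\chi(f))$, there is a basic monomial $\mu'$ of degree less than $d$ with
$$[\mu']R_\chi(f)\ne0\qquad\text{and}\qquad[\mu]R_\chi(x\mu')\ne0.$$

Consider the at most $d$ clauses that are active in $\mu'$ but not in $\mu$. By Lemma 10(a), their bodies lie in $\pi(\mu,\chi)$, and their chain atoms witnessed in $\mu'$ have index at most $d$. Since $2d<w$, Lemma 9 lets us add a head of each of these clauses to $\pi(\mu,\chi)$, one after another, staying in $\mathcal Q$.

Let $\chi'$ select these heads and agree with $\chi$ elsewhere. By Lemma 10(a), $\pi(\mu',\chi')$ is a subset of the enlarged set, so $(\mu',\chi')$ is admissible. Applying Lemma 10(b) to $\mu'$ and each monomial of $f$ gives
$$[\mu']R_{\chi'}(f)=[\mu']R_\chi(f)\ne0.$$
Hence $f\notin\mathcal J$, as required. Therefore $\Psi\nvdash_d1$, where $d=\Omega(u^2)$.

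### 5.5 Completing the proof of Theorem 2

Split each clause of $\Psi$ into 3-clauses in the usual way, using private extension variables. The original clauses have constant width, so each can be rederived in constant space. The $O(u)$ upper bound is preserved.

For the lower bound, replace each extension variable by the Boolean function of the subclause that it represents. These functions have constant degree, and each new clause becomes zero or a multiple of its original clause. A refutation of degree $D'$ therefore gives $\Psi\vdash_{O(D')}1$, so $D'=\Omega(u^2)$.

PCR simulates resolution of width $w'$ in degree at most $w'+1$. So the resolution width is $\Omega(u^2)$, and by [3] so is the clause space. ∎
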